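\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}
\numberwithin{equation}{section}

\title{On the log canonical divisor of the base space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14D22; Secondary 14E30, 14D07}
\keywords{Viehweg hyperbolicity, log canonical pairs, moduli of stable pairs, Higgs sheaves}

\begin{document}

\begin{abstract}
We prove that the log canonical divisor of the base of an effectively parametrized smooth family is ample away from the boundary. We also prove that moduli maps of log smooth families of general type extend to every log canonical compactification of the base.
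\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

This paper concerns the positivity of the log canonical divisor on the base of a smooth family. All varieties are complex. We begin with the following theorem, which was conjectured by Viehweg.

\begin{thm}[Viehweg hyperbolicity, see \cite{VZ1}, \cite{CP}, and \cite{PS}]\label{thm1.1}
Let $Y$ be a smooth projective variety, let $D$ be a simple normal crossing divisor on $Y$, and put $U:=Y\setminus D$. Let $f\colon X\to U$ be a smooth projective morphism whose fibers are connected and have good minimal models. If $f$ has maximal variation, then $K_Y+D$ is big.
\end{thm}

Bigness gives no information at a prescribed point of $U$. For effectively parametrized families of canonically polarized manifolds, Viehweg and Zuo asked whether $\Omega^1_Y(\log D)$ is weakly positive \emph{over $U$} (see \cite[Problem 1.5 (a)]{VZ1}). This predicts that its determinant $K_Y+D$ is weakly positive over $U$. Our first theorem proves this prediction in a stronger form.

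\begin{thm}[Ampleness]\label{thm1.2}
Let $Y$, $D$, and $f\colon X\to U$ be as in Theorem \ref{thm1.1}. Assume that $f$ is not birationally isotrivial over any curve in $U$. Then $K_Y+D$ is ample with respect to $U$, that is, its augmented base locus is contained in $D$.
\end{thm}

\begin{cor}\label{cor1.3}
Let $U=Y\setminus D$ carry a family of canonically polarized manifolds, or of polarized manifolds with torsion canonical bundle, whose moduli map is quasi-finite. Then $|k(K_Y+D)|$ embeds $U$ for some $k>0$.
\end{cor}

\begin{rem}\label{rem1.4}
Theorem \ref{thm1.2} does not follow formally from the hyperbolicity of $U$. Blow up a point on a product of two curves of genus two, and remove three points from the exceptional curve. The resulting surface is Brody hyperbolic and all its subvarieties are of log general type, but its log pluricanonical maps contract a curve.

We do not prove that the vector bundle $\Omega^1_Y(\log D)$ is weakly positive. That part of the problem of Viehweg and Zuo is not settled here.
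\end{rem}

Theorem \ref{thm1.2} comes from an extension property. By a \emph{log smooth family of general type} we mean $f\colon (X,B)\to U$, where $U$ is smooth, $f$ is smooth and projective with connected fibers, $B$ is a $\mathbb Q$-divisor with coefficients in $[0,1)$ and relatively simple normal crossing support, and $K_X+B$ is $f$-big. The canonical model of the generic fiber defines a rational map $\mu\colon U\dashrightarrow \overline M$ to a projective coarse moduli space of stable pairs (see \cite[Theorem 8.2]{Ko}).

\begin{thm}[Extension of moduli maps]\label{thm1.5}
Let $(Y,\Delta)$ be a log canonical pair. Let $U\subset Y$ be a smooth dense open subset such that every prime divisor contained in $Y\setminus U$ has coefficient one in $\Delta$. Let $f\colon (X,B)\to U$ be a log smooth family of general type. Then $\mu$ extends to a morphism $Y\to\overline M$.

More generally, let $\varphi\colon Y\to Z$ be a projective morphism with $\varphi_*\mathscr O_Y=\mathscr O_Z$ such that $-(K_Y+\Delta)$ is $\varphi$-semiample. Then $\mu=\mu_Z\circ\varphi$ for a morphism $\mu_Z\colon Z\to\overline M$.
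\end{thm}

For example, if $Y$ is klt and $Y\setminus U$ has codimension at least two, then $\mu$ extends to $Y$.

\begin{rem}\label{rem1.6}
Let $Y=\mathbb A^2$ and $D=\{xy(x-y)=0\}$. Over $U=Y\setminus D$, consider $\mathbb P^1$ with the points $0,1,\infty,x/y$, each of weight $2/3$. Then $\mu$ does not extend to the origin. The pair $(Y,\frac23D)$ is log canonical and $(Y,D)$ is not. So neither assumption on $\Delta$ can be removed.
\end{rem}

\begin{cor}\label{cor1.7}
Let $U=Y\setminus D$ be as in Theorem \ref{thm1.1}, and let $U$ carry a log smooth family of general type. Let $Y\dashrightarrow Y'$ be a birational contraction to a normal projective variety such that $(Y',D')$ is log canonical, where $D'$ is the pushforward of $D$.
\begin{itemize}
\item[(i)] The map $\mu$ is a morphism on $Y'$. It factors through every $(K_{Y'}+D')$-negative extremal contraction, and through the Iitaka fibration if $K_{Y'}+D'$ is semiample.
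\item[(ii)] If $\mu$ is quasi-finite on $U$, then $Y\dashrightarrow Y'$ is an open immersion on $U$.
\end{itemize}
\end{cor}

Thus the whole minimal model program of $(Y,D)$ runs over $\overline M$. If $\mu$ is quasi-finite, then a log canonical model of $(Y,D)$ is a compactification of $U$ which maps to $\overline M$. Our method also gives the following.

\begin{thm}\label{thm1.8}
Let $U=Y\setminus D$ be as in Theorem \ref{thm1.1}. Assume that $U$ carries either a log smooth family of general type with quasi-finite moduli map, or a polarized variation of $\mathbb Z$-Hodge structure whose period map has discrete fibers. Then $K_Y+D$ is ample with respect to $U$.
\end{thm}

Let us compare these statements with earlier work. Theorem \ref{thm1.1} has been extended to pairs in \cite{WW} and to stacks in \cite{CZ}; the conclusion there is again bigness. For families of curves, extension theorems were proved by Moret-Bailly \cite{MB} over regular bases, by de Jong and Oort \cite{dJO} over normal crossing pairs, and by Mochizuki \cite{Mo} over log regular bases. For abelian varieties there is Borel's theorem \cite{Bo}. Hacking, Keel, and Tevelev \cite{HKT} compared the log canonical and stable pair compactifications for del Pezzo surfaces.

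Kebekus and Kov\'acs \cite{KK} related the moduli map birationally to the minimal model program of a base of dimension at most three (see also \cite{Ta}). Recently Costantini, Greb, and Tamborini \cite[Theorem 1.1]{CGT} factored the period map of a family of abelian varieties through the minimal model program when the base is projective or is a surface. They name the log minimal model program in higher dimension as the obstacle to going further. Their aim was to remove the positivity hypotheses of \cite[Assumptions 1.1]{MVZ}, one of which is the conclusion of Theorem \ref{thm1.8}.

Our proof starts from Viehweg's fiber product trick \cite{V} and the Higgs sheaves of Viehweg and Zuo \cite{VZ1}. The new step is to restrict these sheaves to the exceptional divisors over a point of $Y$. A Schwarz lemma, in the spirit of \cite{VZ3} and \cite{TY}, shows that the restriction has only the poles allowed by the different. The negativity of kernels of Higgs fields on boundary strata, in the form developed by Fujino and Fujisawa (\cite{FF1} and \cite{FF2}), is then played against the theorem of Campana and P\u aun \cite{CP}. We do not assume the existence of minimal models of log canonical pairs.

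The paper is arranged as follows. Section \ref{sec2} recalls what we need on log canonical pairs and Hodge bundles. In Section \ref{sec3} we introduce Higgs data and study them on boundary curves. Section \ref{sec4} contains the descent theorem, from which the results above are deduced in Section \ref{sec5}. The Higgs datum of a family is constructed in Section \ref{sec6}.

\section{Preliminaries}\label{sec2}

\subsection{Basic definitions}
Varieties are irreducible and quasi-projective, and boundaries have rational coefficients. We follow the terminology of \cite{KM}. A \emph{birational contraction} is a birational map whose inverse contracts no divisor. A $\mathbb Q$-Cartier divisor $L$ on a projective variety is \emph{ample with respect to} an open set $U$ if, for an ample divisor $H$, the sheaf $\mathscr O(kL-H)$ is generated over $U$ by global sections for some $k>0$.

\subsection{Log canonical pairs}

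\begin{say}[Local models]\label{say2.1}
Let $(Y,D)$ be a $\mathbb Q$-factorial dlt pair of dimension $d\geq2$ with $D$ reduced. Let $E$ be a component of $D$, and put $\Gamma:=\Diff_E(D-E)$. Outside a closed subset of codimension at least two in $E$, each point of $E$ has an analytic neighborhood in $Y$ of one of the following forms (see \cite[Proposition 16.6]{K+}). Here $P$ is a polydisc with coordinates $x_1,\dots,x_d$, and $E$ is given by $x_1=0$.
\begin{itemize}
\item[(A)] $Y=P$ and $D=\{x_1x_2=0\}$. We put $z:=x_2$, $b:=1$, and $r:=1$.
\item[(B)] $Y=P/(\mathbb Z/r)$ and $D=E$, where $r\geq1$ and the group acts on $x_1$ and $x_2$ by faithful characters. We put $z:=x_2^r$ and $b:=1-1/r$.
\end{itemize}
In both cases $z,x_3,\dots,x_d$ restrict to coordinates on $E$, and $\Gamma=b\{z=0\}$.
\end{say}

\begin{lem}\label{lem2.2}
Let $(Y,\Delta)$ be a log canonical pair of dimension at least two, and let $y\in Y$ be a closed point. After shrinking $Y$ around $y$, there are a projective birational morphism $\pi\colon Y_1\to Y$ and a $\mathbb Q$-factorial dlt pair $(Y_1,\Delta_1)$ with the following properties:
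\begin{itemize}
\item $\Delta_1\geq\pi^{-1}_*\Delta$, and $\lfloor\Delta_1\rfloor$ contains all exceptional divisors;
\item $K_{Y_1}+\Delta_1\sim_{\mathbb Q,Y}0$;
\item $\pi^{-1}(y)$ has pure codimension one.
\end{itemize}
\end{lem}

\begin{proof}
Adding small multiples of general hyperplane sections through $y$, we may assume that $y$ is a log canonical center. Take a dlt blow-up $(Y_0,\Delta_0)$ which extracts a divisor over $y$. Let $G\leq\lfloor\Delta_0\rfloor$ be the sum of the divisors mapped to $y$.

Since $K_{Y_0}+\Delta_0\sim_{\mathbb Q,Y}0$, a $(K_{Y_0}+\Delta_0-G)$-minimal model program over $Y$ with scaling terminates by \cite[Theorem 1.1]{Bi}. On the resulting model $Y_0'$, the pushforward $G'$ of $G$ is anti-nef over $Y$. It is nonzero, because on a common resolution the pull-back of $G'$ is at least that of $G$. Hence $\Supp G'$ is the whole fiber over $y$ by \cite[Lemma 3.39]{KM}. The pair $(Y_0',\Delta_0')$ is log canonical and $G'$ is $\mathbb Q$-Cartier. So a dlt blow-up of this pair has the required properties.
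\end{proof}

Let $E$ be a normal variety with a boundary $\Gamma$. Let $\gamma\colon C\to E$ be a morphism from a smooth projective curve into the locus where $E$ and $\Supp\Gamma$ are smooth. Assume that $\gamma(C)\not\subset\Supp\Gamma$ and that $\gamma^*\Gamma$ is integral. Where $\Gamma=b\{z=0\}$ in local coordinates $z,x_3,x_4,\dots$, we let $T_\gamma(\Gamma)\subset\gamma^*T_E$ be generated by $z^b\partial_z,\partial_{x_3},\partial_{x_4},\dots$. Here $z^b$ means a function on $C$ of order $b\ord\gamma^*z$.

\begin{lem}[see \cite{CP}]\label{lem2.3}
Let $(E,\Theta)$ be a projective log canonical pair with $\dim E\geq1$ and $K_E+\Theta\equiv0$. Let $0\leq\Gamma\leq\Theta$, and let $H$ be ample. Let $E^0$ and $E^*$ be dense open subsets such that $E\setminus E^0$ has codimension at least two. Then there is a curve $\gamma\colon C\to E^0$ as above which meets $E^*$, such that $T_\gamma(\Gamma)$ is nef and $\gamma_*C$ is numerically a positive multiple of $H^{\dim E-1}$.
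\end{lem}

\begin{proof}
We may assume that $E^0$ and $\Supp\Theta\cap E^0$ are smooth. Take a log resolution which is an isomorphism over $E^0$, and add all exceptional divisors to the strict transform of $\Theta$. The resulting log canonical divisor is pseudo-effective. By \cite[Theorem 1.3]{CP}, on an adapted cover every quotient of the orbifold cotangent bundle has nonnegative degree with respect to the pull-back of $H^{\dim E-1}$. The bundle itself has degree zero.

Let $\widetilde E$ be the normalization of $E$ in this cover. We obtain a reflexive sheaf on $\widetilde E$ which is semistable of degree zero with respect to the pull-back of $H$. By \cite{Fl}, it remains semistable on a general complete intersection curve $C$ of high degree. Thus $T_\gamma(\Theta)$ is nef. After a finite cover of $C$, the divisor $\gamma^*\Gamma$ is integral. The inclusion $T_\gamma(\Theta)\subset T_\gamma(\Gamma)$ is generically an isomorphism, so $T_\gamma(\Gamma)$ is nef.
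\end{proof}

\subsection{Hodge bundles}

\begin{say}\label{say2.4}
Let $D'$ be a simple normal crossing divisor on a smooth variety $Y'$. Consider a polarized variation of $\mathbb R$-Hodge structure on $Y'\setminus D'$ with unipotent local monodromies. Let $\mathscr E$ be the associated graded bundle of its canonical extension, and let $\theta\colon\mathscr E\to\Omega^1_{Y'}(\log D')\otimes\mathscr E$ be the Higgs field. We use three standard facts.
\begin{itemize}
\item[(H1)] The pair $(\mathscr E,\theta)$ is compatible with pull-back to curves not contained in $D'$.
\item[(H2)] If $t$ is a local equation of $D'$, then local frames of $\mathscr E$ and $\mathscr E^\vee$ have Hodge norm $O(|t|^{-\varepsilon})$ for every $\varepsilon>0$ (see \cite{Sc} and \cite[Theorem 5.21]{CKS}).
\item[(H3)] If $Y'$ is a projective curve, then every subsheaf of $\ker\theta$ has nonpositive degree (see \cite{Zu}).
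\end{itemize}
\end{say}

\begin{lem}[see \cite{FF1} and \cite{FF2}]\label{lem2.5}
Let $E'$ be a component of $D'$. Let $\gamma\colon C\to E'$ be a nonconstant morphism from a smooth projective curve whose image is not contained in $D'-E'$. If a subsheaf $\mathscr K\subset\gamma^*\mathscr E$ is killed by
\[
\gamma^*\theta\colon\gamma^*\mathscr E\to\gamma^*\Omega^1_{Y'}(\log D')\otimes\gamma^*\mathscr E,
\]
then $\deg\mathscr K\leq0$.
\end{lem}

\begin{proof}
The monodromy weight filtration of the residue along $E'$ induces a filtration of $\mathscr E|_{E'}$ by $\theta$-stable subbundles. Each graded piece, with the field induced by $\theta$, is the canonically extended system of Hodge bundles of a unipotent polarizable variation on $E'\setminus(D'-E')$ (see \cite[Section 5]{FF1} and \cite[7.8--7.11]{FF2}). By (H1) and (H3), each graded piece of the induced filtration on $\mathscr K$ has nonpositive degree.
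\end{proof}

\section{Higgs data and boundary curves}\label{sec3}

The next definition isolates what we use about a family.

\begin{defn}[Higgs data]\label{def3.1}
A \emph{Higgs datum} on a smooth variety $U$ consists of:
\begin{itemize}
\item a polarized variation of $\mathbb Z$-Hodge structure on a dense open set $U_0\subset U$, with Higgs field $\theta$;
\item a nowhere vanishing holomorphic section $e$ of the smallest piece of its Hodge filtration;
\item a smooth projective compactification $W_0$ of $U_0$, and a nef $\mathbb Q$-divisor $L_0$ on $W_0$ supported outside $U_0$.
\end{itemize}
We require two conditions, in which $|\cdot|$ is the Hodge norm.
\begin{itemize}
\item[(D1)] For every compact set $K\subset U$, there is $c>0$ such that $|\theta(v)^ke|\leq c|e|$ for all $k$ and all unit tangent vectors $v$ at points of $K\cap U_0$. Here we fix any Hermitian metric on $U$.
\item[(D2)] Let $(T,0)$ be a smooth pointed curve with local parameter $t$, and let $\gamma\colon T\to W_0$ be a morphism with $\gamma(T\setminus0)\subset U_0$. Then
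\[
\log|e|(\gamma(t))=\ord_0(\gamma^*L_0)\log|t|+o(\log|t|).
\]
\end{itemize}
\end{defn}

In this section and the next, we fix a Higgs datum and an integer $n$ with $\theta^{n+1}e=0$.

\begin{defn}[Admissible pairs]\label{def3.2}
An \emph{admissible pair} is a normal variety $Y$ with a reduced divisor $D$ and a rational map $h\colon Y\dashrightarrow U$. We require that the image of $h$ meets $U_0$, and that $h$ is a morphism at the generic point of every prime divisor not contained in $D$.

Let $\pi\colon W\to Y$ be a projective resolution on which the map to $W_0$ is a morphism. Let $L_W$ be the pull-back of $L_0$, and put $L_Y:=\pi_*L_W$. If $L_Y$ is $\mathbb Q$-Cartier, we put
\[
N:=\pi^*L_Y-L_W,\qquad \Sigma(Y):=\pi(\Supp N).
\]
\end{defn}

By \cite[Lemma 3.39]{KM}, the divisor $N$ is effective and $\Supp N=\pi^{-1}(\Sigma(Y))$. The set $\Sigma(Y)$ has codimension at least two and does not depend on $W$.

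Admissibility is preserved by finite covers, by projective birational morphisms if the exceptional divisors are added to $D$, and by general hyperplane sections $Y^H$. In the last case, if $\dim Y\geq3$ and $L_Y$ is $\mathbb Q$-Cartier, then $L_{Y^H}=L_Y|_{Y^H}$ and $\Sigma(Y^H)=\Sigma(Y)\cap Y^H$.

\begin{lem}[Schwarz lemma]\label{lem3.3}
Let $\Omega\subset\mathbb C$ be a neighborhood of the closed unit disc, with coordinate $\zeta$, and let $\Xi\subset\Omega\setminus\{0\}$ be finite. On $\Omega\setminus\Xi$, consider a polarized variation of Hodge structure, a holomorphic section $e$ of its system of Hodge bundles, and a positive function $\rho$ with $\log\rho$ harmonic. Write $\theta$ for $\theta(\partial_\zeta)$, and put $u_k:=\rho|\theta^ke|^2$. Assume that $\theta^{n+1}e=0$, that $u_0\leq1$, and that every $u_k$ tends to zero at $\Xi$. Then $u_k(0)\leq(n(n+1))^k$.
\end{lem}

\begin{proof}
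Write $\partial\bar\partial$ for $\partial_\zeta\partial_{\bar\zeta}$. By Griffiths' curvature formula \cite{Gr}, a nonvanishing holomorphic section $s$ satisfies
\[
\partial\bar\partial\log|s|^2\geq(|\theta^*s|^2-|\theta s|^2)/|s|^2.
\]
If $s=\theta s'$, then $|\theta^*s||s'|\geq|s|^2$. Hence, for $k\geq1$ and wherever $u_k>0$,
\[
\partial\bar\partial\log u_k\geq u_k/u_{k-1}-u_{k+1}/u_k.
\]
Put $w:=1-|\zeta|^2$ and $v_k:=w^{2k}u_k$. Since $\partial\bar\partial\log w=-w^{-2}$, we get
\[
w^2\partial\bar\partial\log v_k\geq v_k/v_{k-1}-v_{k+1}/v_k-2k.
\]
Let $m_k$ be the maximum of $v_k$ on the closed disc. If $k\geq1$ and $m_k>0$, then it is attained at an interior point outside $\Xi$. At that point the last inequality gives $m_k/m_{k-1}\leq m_{k+1}/m_k+2k$. As $m_{n+1}=0$, descending induction yields $m_k/m_{k-1}\leq n(n+1)$. Finally, $m_0\leq1$.
\end{proof}

The following proposition is the heart of the paper.

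\begin{prop}\label{prop3.4}
Let $(Y,D)$ be an admissible $\mathbb Q$-factorial dlt pair of dimension $d\geq2$. Let $E$ be a projective component of $D$, and put $\Gamma:=\Diff_E(D-E)$. Let $E^0\subset E\setminus\Sigma(Y)$ be a dense open set such that, near each point of $E^0$, the pair has one of the forms in \ref{say2.1} and $h$ is a morphism on $Y\setminus D$.

Then there is a dense open set $E^*\subset E\setminus\Supp\Gamma$ with the following property. If a nonconstant curve $\gamma\colon C\to E^0$ meets $E^*$, if $\gamma^*\Gamma$ is integral, and if $T_\gamma(\Gamma)$ is nef, then $\deg\gamma^*L_Y=0$.
\end{prop}

\begin{proof}
\emph{Step 1.} By resolution and Kawamata's covering trick, there is a projective, generically finite, surjective morphism $p\colon Y'\to Y$ from a smooth variety with the following properties. The map $Y'\to W_0$ is a morphism, and the pull-back $L'$ of $L_0$ is integral. The preimages of $D$ and of $W_0\setminus U_0$ lie in a simple normal crossing divisor $D'$, around which the monodromies are unipotent. Let $\mathscr E$ be as in \ref{say2.4}, and put $\mathscr E':=\mathscr E\otimes\mathscr O_{Y'}(-L')$.

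By (D2), (H1), and (H2), the section $e$ of $\mathscr E'$ has order zero along every pointed curve not contained in $D'$. Curves transversal to $D'$, together with Hartogs' theorem, show that $e$ is holomorphic on $Y'$. Curves through an arbitrary point then show that $e$ vanishes nowhere.

\emph{Step 2.} We work near a point $y\in E^0$, with the notation of \ref{say2.1}. Let $\ell$ be a local equation of a Cartier multiple $aL_Y$, and put $\|\cdot\|:=|\ell|^{-1/a}|\cdot|$. Let $t\not\equiv0$ be a holomorphic function with $|t|\leq1$ which vanishes on $p(D')$. Since $y\notin\Sigma(Y)$, we have $L'=p^*L_Y$ over a neighborhood of $y$. By Step 1, (H2), and the properness of $p$, we may shrink $P$ so that
\[
\|e\|\leq c_\varepsilon|t|^{-\varepsilon}\quad\text{for every }\varepsilon>0.
\]

Put $\eta_1:=x_1\partial_{x_1}$ and $\eta_j:=\partial_{x_j}$ for $j\geq3$. Put $\eta_2:=x_2\partial_{x_2}$ in case (A), and $\eta_2:=\partial_{x_2}$ in case (B). Let $\eta$ be a combination of the $\eta_i$ with small constant coefficients. Let $x$ be a point of a fixed smaller polydisc with $t(x)\neq0$. The flow of $\eta$ through $x$ maps a neighborhood of the closed unit disc into $P$ and avoids the preimage of $D$. So this disc maps holomorphically to $U$.

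On the disc, put $u_k:=|t|^{4\varepsilon}\|\theta(\eta)^ke\|^2$. Then $u_0\leq c_\varepsilon^2|t|^{2\varepsilon}$. By (D1), the ratio $u_k/u_0$ is bounded, with a bound which may depend on the disc. Thus every $u_k$ tends to zero at the zeros of $t$. Lemma \ref{lem3.3} now bounds $u_k$ at $x$ \emph{independently of the disc}. The operators $\theta(\eta_i)$ commute. By polarization, every monomial in them, applied to $e$, has $\|\cdot\|$-norm $O(|t|^{-\varepsilon})$ for every $\varepsilon>0$.

Put $\xi_2:=x_2\partial_{x_2}$, and $\xi_i:=\eta_i$ for $i\neq2$. These vector fields descend to $Y$. For a multi-index $\alpha$, put $e_\alpha:=\prod_i\theta(\xi_i)^{\alpha_i}e$. In case (B) we have $\xi_2=x_2\eta_2$ and $|x_2|=|z|^{1-b}$. So in both cases
\[
\|e_\alpha\|=O\bigl(|z|^{(1-b)\alpha_2}|t|^{-\varepsilon}\bigr)\quad\text{for every }\varepsilon>0.
\]
By (H2), the same bound holds for each coefficient $g$ of $e_\alpha$ in a local frame of $\mathscr E'$ on $Y'$. Therefore
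\begin{equation}\label{eq3.1}
g\ \text{ and }\ g^r/z^{r(1-b)\alpha_2}\ \text{ are holomorphic on }Y'.
\end{equation}

\emph{Step 3.} Choose a component $E'$ of $D'$ which maps onto $E$. There is a dense open subset of $E'$, disjoint from $D'-E'$ and \'etale over the smooth locus of $E\setminus\Supp\Gamma$, along which $T_{Y'}(-\log D')=p^*T_Y(-\log D)$. Let $E^*$ be its image. After a finite cover of $C$, the curve $\gamma$ lifts to a curve $\gamma'\colon C\to E'$ meeting this open subset.

Let $\mathscr T$ be the vector bundle on $C$ which equals $\gamma^*T_Y(-\log D)$ away from $\Supp\Gamma$ and is generated by
\[
\xi_1,\ z^{b-1}\xi_2,\ \xi_3,\dots,\xi_d
\]
in the local models. At a point outside $\Supp\Gamma$ the same description holds with $b=0$, for coordinates with $\gamma^*z\not\equiv0$. There is an exact sequence
\[
0\to\mathscr O_C\to\mathscr T\to T_\gamma(\Gamma)\to0,
\]
in which $\mathscr O_C$ is generated by $\xi_1$. Hence $\mathscr T$ is nef.

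Over a dense open subset of $C$ we have $\mathscr T=\gamma'^*T_{Y'}(-\log D')$. There $\theta^ke$ defines a map
\[
\tau_k\colon\Sym^k\mathscr T\to\gamma'^*\mathscr E'.
\]
By \eqref{eq3.1}, this map is regular on all of $C$. We have $\tau_0\neq0$ by Step 1, and $\tau_{n+1}=0$. Take the largest $k$ with $\tau_k\neq0$, and let $\mathscr K$ be the image of $\tau_k$. Since $\tau_{k+1}=0$, the subsheaf $\mathscr K\otimes\gamma'^*\mathscr O_{Y'}(L')$ of $\gamma'^*\mathscr E$ is killed by $\gamma'^*\theta$. Lemma \ref{lem2.5} gives
\[
\deg\mathscr K+\operatorname{rank}\mathscr K\cdot\deg\gamma'^*L'\leq0.
\]
But $\mathscr K$ is a quotient of a nef bundle, and $L'$ is nef. Thus $\deg\gamma^*L_Y=\deg\gamma'^*L'=0$.
\end{proof}

\section{Descent theorem}\label{sec4}

\begin{thm}[Descent theorem]\label{thm4.1}
Let $(Y,\Delta)$ be a log canonical pair such that $(Y,\lfloor\Delta\rfloor)$ is admissible. Let $\varphi\colon Y\to Z$ be a projective morphism such that $-(K_Y+\Delta)$ is $\varphi$-semiample. Let $W\to Y$ be as in Definition \ref{def3.2}. Then $L_W\cdot C=0$ for every complete curve $C\subset W$ which is mapped to a point of $Z$.
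\end{thm}

We prepare three lemmas.

\begin{lem}\label{lem4.2}
If $(Y,D)$ is an admissible dlt surface, then $\Sigma(Y)\cap D=\emptyset$.
\end{lem}

\begin{proof}
Note that $Y$ is $\mathbb Q$-factorial. Let $y\in D$. By the negativity lemma, $y\notin\Sigma(Y)$ if and only if $L_W$ is numerically trivial over $y$. This condition can be checked on a finite cover. Passing to the local index one cover of $D$, we may assume that $(Y,D)$ is simple normal crossing at $y$.

After shrinking $Y$, there is a sequence $Y_l\to\dots\to Y_0=Y$ of blow-ups of points over $y$ such that $Y_l\to W_0$ is a morphism. We may also assume that $h$ is a morphism on $Y\setminus D$. Let $D_i$ be the reduced preimage of $D$ on $Y_i$. We have $\Sigma(Y_l)=\emptyset$.

Suppose that $\Sigma(Y_i)=\emptyset$. The exceptional curve $E\simeq\mathbb P^1$ of $Y_i\to Y_{i-1}$ meets $D_i-E$ in at most two points. So $T_E(-\log(D_i-E)|_E)$ is nef, and Proposition \ref{prop3.4} gives $L_{Y_i}\cdot E=0$. Hence $L_{Y_i}$ is the pull-back of $L_{Y_{i-1}}$, that is, $\Sigma(Y_{i-1})=\emptyset$. We conclude by descending induction.
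\end{proof}

\begin{lem}\label{lem4.3}
Let $(Y,\Delta)$ be a $\mathbb Q$-factorial dlt pair of dimension $d\geq2$ such that $(Y,\lfloor\Delta\rfloor)$ is admissible. Let $E$ be a projective component of $\lfloor\Delta\rfloor$ with $(K_Y+\Delta)|_E\equiv0$. Then $L_Y\cdot E\cdot H^{d-2}=0$ for every ample divisor $H$.
\end{lem}

\begin{proof}
Put $D:=\lfloor\Delta\rfloor$. Cutting by $d-2$ general hyperplanes and using Lemma \ref{lem4.2}, we see that $D$ contains no component of $\Sigma(Y)$ of codimension two. So $\Sigma(Y)\cap E$ has codimension at least two in $E$. The same is true for the intersection of $E$ with the closure of the indeterminacy locus of $h|_{Y\setminus D}$. Thus, in Proposition \ref{prop3.4}, we can take $E^0$ with complement of codimension at least two.

Put $\Theta:=\Diff_E(\Delta-E)$ and $\Gamma:=\Diff_E(D-E)$. Then $(E,\Theta)$ is log canonical, $K_E+\Theta\equiv0$, and $\Gamma\leq\Theta$. It remains to apply Proposition \ref{prop3.4} to the curve given by Lemma \ref{lem2.3}.
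\end{proof}

\begin{lem}\label{lem4.4}
Let $(Y,\Delta)$ be a log canonical pair such that $(Y,\lfloor\Delta\rfloor)$ is admissible and $L_Y$ is $\mathbb Q$-Cartier. Then $\Sigma(Y)=\emptyset$.
\end{lem}

\begin{proof}
Suppose not. After cutting by general hyperplanes and shrinking, we may assume that $\Sigma(Y)$ is a single point $y$ and that $d:=\dim Y\geq2$. Take $\pi\colon Y_1\to Y$ as in Lemma \ref{lem2.2}, and let $H$ be very ample on $Y_1$.

The divisor $N_1:=\pi^*L_Y-L_{Y_1}$ is the pushforward of the divisor $N$ of Definition \ref{def3.2}. So it is effective, and its support is exactly the divisor $\pi^{-1}(y)$. By Lemma \ref{lem4.3}, we have $N_1\cdot E\cdot H^{d-2}=0$ for every component $E$ of $N_1$. Hence $N_1^2\cdot H^{d-2}=0$. However, on a general surface cut out by $d-2$ members of $|H|$, the divisor $N_1$ restricts to a nonzero divisor contracted by a birational morphism. Its self-intersection is negative, a contradiction.
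\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4.1}]
First let $\varphi$ be the identity. We may assume that $d=\dim Y\geq2$. Fix $y\in Y$, and take $\pi\colon Y_1\to Y$ as in Lemma \ref{lem2.2}. By Lemma \ref{lem4.4}, we have $\Sigma(Y_1)=\emptyset$. So $L_{Y_1}$ is $\pi$-nef, and it pulls back to $L_W$ when $W$ dominates $Y_1$. Each component $E$ of $\pi^{-1}(y)$ is a divisor, and $L_{Y_1}|_E$ has degree zero against $H^{d-2}$ by Lemma \ref{lem4.3}. A nef divisor with this property is numerically trivial. This proves the first case.

We reduce the general case to the first one by taking a cone. We may assume that $Z$ is affine and that $\varphi_*\mathscr O_Y=\mathscr O_Z$. Adding a general effective divisor to $\Delta$, we may also assume that $K_Y+\Delta\sim_{\mathbb Q}0$. For an ample line bundle $\mathscr A$, consider the projective birational morphism
\[
Y^+:=\Spec_Y\bigoplus_{k\geq0}\mathscr A^{\otimes k}\longrightarrow Y^c:=\Spec\bigoplus_{k\geq0}H^0(Y,\mathscr A^{\otimes k}).
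\]
It restricts to $\varphi$ on the zero section.

Let $\Delta^+$ be the sum of the zero section and the pull-back of $\Delta$, and let $\Delta^c$ be its pushforward. Then $(Y^+,\Delta^+)$ is log canonical and $K_{Y^+}+\Delta^+\sim_{\mathbb Q}0$. Hence $(Y^c,\Delta^c)$ is log canonical. The map $Y^c\dashrightarrow Y\dashrightarrow U$ makes $(Y^c,\lfloor\Delta^c\rfloor)$ admissible. The resolution $W\times_YY^+\to Y^c$ contracts the copy of $C$ in its zero section. So $L_W\cdot C=0$ by the first case.
\end{proof}

\section{Proofs}\label{sec5}

The following theorem, proved in Section \ref{sec6}, connects the descent theorem with geometry.

\begin{thm}\label{thm5.1}
Let $U$ be a smooth variety, and let $W$ be a smooth projective variety birational to $U$. Let $W^\circ\subset W$ be the open set where $W\dashrightarrow U$ is a morphism, and let $C\subset W$ be an irreducible curve. Assume one of the following.
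\begin{itemize}
\item[(a)] There is a smooth projective morphism $f\colon X\to U$ whose fibers are connected and have good minimal models. The curve $C$ meets $W^\circ$, and the induced family over $C\cap W^\circ$ is not birationally isotrivial.
\item[(b)] There is a log smooth family of general type over $U$ such that $\mu$ is a morphism on $W$ and is nonconstant on $C$.
\item[(c)] There is a polarized variation of $\mathbb Z$-Hodge structure on $U$. The curve $C$ meets $W^\circ$, and the period map is nonconstant on $C\cap W^\circ$.
\end{itemize}
Then there is a Higgs datum on $U$ such that $W_0\dashrightarrow W$ is a morphism and $L_0\cdot C_0>0$ for some curve $C_0\subset W_0$ mapping onto $C$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm1.5}]
It suffices to prove the second assertion. Take a smooth projective model $W$ of $U$ with morphisms to $\overline M$ and to a compactification of $Y$. Let $W_Y$ be the preimage of $Y$. The pair $(Y,\lfloor\Delta\rfloor)$ is admissible for every Higgs datum on $U$. By Theorems \ref{thm4.1} and \ref{thm5.1} (b), the map $\mu$ contracts every curve in a fiber of $W_Y\to Z$. These fibers are connected and $Z$ is normal. So $\mu$ factors through $Z$ by the rigidity lemma.
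\end{proof}

\begin{lem}\label{lem5.2}
In the situation of Theorem \ref{thm1.2} or Theorem \ref{thm1.8}, let $Y\dashrightarrow Z_1$ be a birational contraction, and let $Z_1\to Z$ be a birational morphism of normal projective varieties. Let $D_1$ be the pushforward of $D$. Assume that $(Z_1,D_1)$ is log canonical and that $-(K_{Z_1}+D_1)$ is semiample over $Z$. Then $Y\dashrightarrow Z$ is an open immersion on $U$.
\end{lem}

\begin{proof}
Take a smooth projective variety $W$ dominating $Y$ and $Z_1$, on which $\mu$ is a morphism if we are given a family of general type. Write $p\colon W\to Y$ and $q\colon W\to Z$. The pair $(Z_1,D_1)$ is admissible for every Higgs datum on $U$. By Theorems \ref{thm4.1} and \ref{thm5.1}, no curve contracted by $q$ is mapped by $p$ onto a curve meeting $U$.

The fibers of $q$ are connected. So each fiber of $q$ which meets $p^{-1}(U)$ is mapped by $p$ to a point. Hence the open set $Z_U:=Z\setminus q(p^{-1}(D))$ satisfies $q^{-1}(Z_U)=p^{-1}(U)$, and $p$ induces a proper birational morphism $Z_U\to U$. This morphism contracts no divisor, since $Y\dashrightarrow Z$ is a birational contraction. As $U$ is smooth, it is an isomorphism.
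\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1.2} and \ref{thm1.8}]
The divisor $K_Y+D$ is big. This is Theorem \ref{thm1.1} in the first case, \cite[Theorem A]{WW} for log smooth families, and \cite{BC} for variations of Hodge structure.

By the ACC for log canonical thresholds \cite[Theorem 1.1]{HMX}, there is $\varepsilon_0>0$ with the following property: no reduced $\mathbb Q$-Cartier divisor on a klt variety of dimension $\dim Y$ has log canonical threshold in $(1-\varepsilon_0,1)$. Choose a rational number $0<\varepsilon<\min\{\varepsilon_0,1\}$ such that $K_Y+(1-\varepsilon)D$ is big. By \cite{BCHM}, the klt pair $(Y,(1-\varepsilon)D)$ has a log canonical model $Z$.

The pair $(Z,(1-\varepsilon)D_Z)$ is klt. By \cite{BCHM} again, there is a small projective morphism $Z_1\to Z$ such that $-D_1$ is $\mathbb Q$-Cartier and ample over $Z$. Then $(Z_1,(1-\varepsilon)D_1)$ is klt, so $(Z_1,D_1)$ is log canonical by the choice of $\varepsilon$. Moreover, $-(K_{Z_1}+D_1)\sim_{\mathbb Q,Z}-\varepsilon D_1$ is ample over $Z$. By Lemma \ref{lem5.2}, the map $Y\dashrightarrow Z$ is an open immersion on $U$.

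Now take a common resolution $p\colon W\to Y$, $q\colon W\to Z$ which is an isomorphism over $U$. We have
\[
p^*(K_Y+D)=q^*A+F+\varepsilon p^*D,
\]
where $A$ is ample and $F$ is effective and $q$-exceptional. In particular, $F$ is disjoint from $U$. Let $H$ be ample on $Y$. For large and divisible $k$, the sheaf $q_*\mathscr O_W(-p^*H)\otimes\mathscr O_Z(kA)$ is globally generated. Hence $\mathscr O_Y(k(K_Y+D)-H)$ is generated over $U$ by global sections.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.3}]
For these families, the variation equals the dimension of the image of the moduli map (see \cite[Theorem 1.2]{VZ2}). So Theorem \ref{thm1.2} applies. We then take $H$ very ample in the definition of ampleness with respect to $U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.7}]
Let $U'\subset U$ be the open set on which $Y\dashrightarrow Y'$ is an open immersion. Every prime divisor in $Y'\setminus U'$ is a component of $D'$. So (i) follows from Theorem \ref{thm1.5}. Assertion (ii) is Lemma \ref{lem5.2} with $Z_1=Z=Y'$.
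\end{proof}

\section{On the Higgs datum of a family}\label{sec6}

This section is devoted to Theorem \ref{thm5.1}. We first show that the nef divisor of a Higgs datum may be constructed on a cover.

\begin{say}\label{say6.1}
Let $S\to W$ be a generically finite surjective morphism from a normal projective variety. By flattening and resolution, there is a smooth projective birational model $W_0\to W$ whose normalization in $\mathbb C(S)$ maps to $S$. Replacing $S$ by this normalization, we obtain a finite morphism $\sigma\colon S\to W_0$.

Suppose that $U_0\subset W_0$ and $e$ are given. Let $L_S$ be a nef $\mathbb Q$-Cartier divisor on $S$, supported outside $\sigma^{-1}(U_0)$, which satisfies (D2) for pointed curves in $S$. Let $F$ be a prime divisor on $W_0$, and let $F'$ be a prime divisor over $F$ with ramification index $j$. Take a general curve transversal to $F$, with parameter $t$, and lift it through $F'$. By (D2), the coefficient of $F'$ in $L_S$ equals $j\lim\log|e|/\log|t|$. The limit does not depend on $F'$. Hence $L_S=\sigma^*L_0$ for a $\mathbb Q$-divisor $L_0$ on $W_0$. This divisor is nef and satisfies (D2), since pointed curves lift to $S$ after a finite base change.
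\end{say}

\begin{say}[Locally stable models]\label{say6.2}
In cases (a) and (b) of Theorem \ref{thm5.1}, there are $S\to W$ as above and a projective locally stable family $g\colon(X^s,B^s)\to S$ with the following properties. We put $B=0$ in case (a).
\begin{itemize}
\item[(S1)] Over a dense open set $S^*\subset S$, the fibers of $g$ are minimal or canonical models of the corresponding fibers of $f$.
\item[(S2)] For every sufficiently divisible $m\geq2$, the sheaf
\[
\mathscr G:=g_*\mathscr O_{X^s}(m(K_{X^s/S}+B^s))
\]
is nonzero, locally free, nef, and compatible with base change.
\end{itemize}
In case (a), we take a relative good minimal model of a weak semistable reduction (see \cite[Sections 4 and 5]{Fn1}, and \cite[Corollary 4.57]{Ko} for local stability). In case (b), we pull back a stable family from a finite cover of $\overline M$ (see \cite{Ko} and \cite{KP}, and \cite{Fn2} for nefness). Both properties survive the replacement in \ref{say6.1}, which we make from now on.

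Let $r$ be the rank of $\mathscr G$. For sections $s_1,\dots,s_r$ of $m(K_{X_y}+B_y)$ on a fiber $X_y$ of $f$, put
\[
\nu(s_1\wedge\dots\wedge s_r):=\int_{X_y^r}\bigl|\det(s_j(x_i))\bigr|^{2/m}.
\]
This is finite because $(X_y,B_y)$ is klt. Over $S^*$, it can be computed on the fibers of $g$.
\end{say}

\begin{lem}\label{lem6.3}
Let $s_1,\dots,s_r$ be a frame of $\mathscr G$ near a point $s_0\in S$, and put $\nu:=\nu(s_1\wedge\dots\wedge s_r)$.
\begin{itemize}
\item[(i)] On $S^*$, the function $\nu$ is bounded below by a positive constant near $s_0$.
\item[(ii)] Along any pointed curve through $s_0$ which meets $S^*$, we have $\nu=O(|t|^{-\varepsilon})$ for every $\varepsilon>0$.
\end{itemize}
\end{lem}

\begin{proof}
The fiber over $s_0$ is reduced, and the $s_j$ are linearly independent on it. So it contains smooth points $x_1,\dots,x_r$ outside $\Supp B^s$ with $\det(s_j(x_i))\neq0$. Integrating near $(x_1,\dots,x_r)$ gives (i).

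For (ii), expand the determinant. Since $2/m\leq1$, it suffices to bound each $\int|s_j|^{2/m}$. Take a log resolution of the family over the curve, with local coordinates $z_1,\dots,z_a,w_1,w_2,\dots$ such that $t=\prod z_i^{a_i}$. By local stability, and because the general fiber is klt, the measure $|s_j|^{2/m}$ is at most a constant times
\[
\Bigl|\frac{d\log z_1\wedge\dots\wedge d\log z_a}{d\log t}\Bigr|^2\prod_l\frac{|dw_l|^2}{|w_l|^{2b_l}},\qquad b_l<1.
\]
Its integral over a fiber is $O(|\log|t||^{a-1})$ (compare \cite{BJ}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5.1}]
We treat (a) and (b) in Steps 1--3, and (c) in Step 4. Fix a smooth projective curve $\gamma\colon C'\to S$ which maps onto $C$. The sufficiently divisible integer $m$ will be chosen in Step 3, depending on $\gamma$.

\emph{Step 1: the datum and \textup{(D2)}.} Choose a dense open set $U_0\subset U\cap W_0$ with $\sigma^{-1}(U_0)\subset S^*$, on which $f_*\mathscr O_X(m(K_{X/U}+B))$ has a frame $s_1,\dots,s_r$. Let $X^r$ be the $r$-fold fiber product over $U$, with the sum of the pull-backs of $B$ as its boundary. Let $n$ be its relative dimension. Then $s:=\det(s_j(x_i))$ is a relative $m$-canonical form on $X^r$ over $U_0$, with poles bounded by $m$ times the boundary.

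Take an $m$-th root of $s$, resolve, and shrink $U_0$. We obtain a smooth projective family $\widehat X\to U_0$, a generically finite morphism $\psi\colon\widehat X\to X^r|_{U_0}$, and a relative $n$-form $e$ with $e^{\otimes m}=\psi^*s$. The form $e$ is holomorphic, because the boundary is klt. We use the variation given by the primitive cohomology of degree $n$ of the fibers of $\widehat X$.

The function $|e|^2$ is a constant multiple of $\nu(s_1\wedge\dots\wedge s_r)$. Regard $s_1\wedge\dots\wedge s_r$ as a rational section of $\det\mathscr G$, and let $mL_S$ be its divisor. Then $L_S$ is nef by (S2), and it satisfies (D2) by Lemma \ref{lem6.3}. We obtain $L_0$ from \ref{say6.1}.

\emph{Step 2: condition \textup{(D1)}.} This condition is local on $U$. Near a given point of $U$, Kawamata's covering trick gives a finite cover of $X^r$, smooth over the base, which is so highly ramified along the boundary that $s$ pulls back to a holomorphic form. Replacing $\widehat X$ by a generically finite cover multiplies all $|\theta(v)^ke|^2$ by the same degree. By continuity, we are also free to shrink $U_0$. So we may assume that the boundary is zero. We write $X$ for this new family.

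In local fiber coordinates on $X$, write $e=u\,\psi^*(dx)$, where $dx=dx_1\wedge\dots\wedge dx_n$. The function $u$ is holomorphic, since $u^m$ is. Contraction with $dx$, followed by $u\psi^*$, gives globally defined maps
\[
\rho_k\colon\psi^*\textstyle\bigwedge^kT_{X/U}\to\Omega^{n-k}_{\widehat X/U_0},\qquad\rho_0(1)=e.
\]
For a vertical vector field $\xi$ on $\widehat X$, we have $\xi\lrcorner\rho_k(\lambda)=\pm\rho_{k+1}(d\psi(\xi)\wedge\lambda)$. The Kodaira--Spencer classes of $\widehat X$ and of $X$ have the same image in $H^1(\widehat X_y,\psi^*T_{X_y})$. Hence, as in \cite{VZ1}, the class $\theta(v)^ke$ is represented in Dolbeault cohomology by
\[
\beta=\pm u\,\psi^*\bigl(\kappa(v)^k\lrcorner\,dx\bigr).
\]
Here $\kappa(v)$ is a smooth Kodaira--Spencer form of $X\to U$. We choose it to depend continuously on $v$ over $U$, and not only over $U_0$.

Let $\omega$ and $\widehat\omega$ be fiberwise K\"ahler forms coming from relatively ample line bundles on $X$ and $\widehat X$. Put $\omega_\delta:=\psi^*\omega+\delta\widehat\omega$ for $\delta>0$. The class $e$ is primitive for $\omega_\delta$, and $\theta$ commutes with the Lefschetz operator. So $\theta(v)^ke$ is primitive for $\omega_\delta$. By the Hodge--Riemann relations, its Hodge norm is, up to a universal constant, the $L^2$-norm of its $\omega_\delta$-harmonic representative. The latter is at most the $L^2$-norm of $\beta$. Since $\omega_\delta\geq\psi^*\omega$, we obtain
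\[
|\theta(v)^ke|^2\leq c\int_{\widehat X_y}|u|^2\,\psi^*\bigl(|dx|^2_\omega\bigr)\,\omega_\delta^n
\]
for unit vectors $v$. The constant $c$ depends only on $n$ and on $\sup|\kappa(v)|_\omega$, so it is locally bounded on $U$. As $\delta\to0$, the integral tends to a fixed multiple of $|e|^2$. This proves (D1).

\emph{Step 3: positivity.} We must show that $\deg\gamma^*\det\mathscr G>0$ for sufficiently divisible $m$. In case (b), the stable family over $C'$ has maximal variation, and the inequality is the bigness of determinants of pushforwards proved in \cite{KP}.

Consider case (a). Let $S^\circ$ be the preimage of $W^\circ$. By the invariance of plurigenera \cite{Si}, the sheaf $f_*\omega_{X/U}^{\otimes m}$ is locally free and compatible with base change. Let $\mathscr F$ be its pull-back to $S^\circ$. The function $\nu$ is continuous and positive on local generators of $\det\mathscr F$.

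The bundles $\det\mathscr F$ and $\det\mathscr G$ agree on a dense open set. By Lemma \ref{lem6.3}, applied to curves transversal to the divisors of $S^\circ$, they agree on all of $S^\circ$. By continuity, the lower bound in Lemma \ref{lem6.3} (i) therefore holds on $S^\circ$, near every point of $S$.

After a finite cover of $C'$, the pull-back of $f$ has a semistable model $\bar f\colon\overline X\to C'$. The proof of Lemma \ref{lem6.3} (ii) applies to $\bar f$. So a local generator of $\det\bar f_*\omega^{\otimes m}_{\overline X/C'}$ has $\nu=O(|t|^{-\varepsilon})$ for every $\varepsilon>0$. On the other hand, $\nu$ is bounded below on a local generator of $\gamma^*\det\mathscr G$. Hence
\[
\det\bar f_*\omega^{\otimes m}_{\overline X/C'}\subset\gamma^*\det\mathscr G.
\]

The family $\bar f$ is not birationally isotrivial, and its general fiber has a good minimal model. By \cite[Theorem 1.1]{Ka}, the left hand side has positive degree for some $m=m_0$. The same then holds for $m=km_0$. Indeed, $\bar f_*\omega^{\otimes m_0}_{\overline X/C'}$ has an ample subbundle. The $k$-th symmetric power of this subbundle maps nontrivially to the nef bundle $\bar f_*\omega^{\otimes km_0}_{\overline X/C'}$, which therefore has positive degree. We take $C_0:=\sigma(\gamma(C'))$.

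\emph{Step 4: case \textup{(c)}.} Let $\mathbb V$ be the given variation, and put $r_p:=\operatorname{rank}F^p$. The smallest piece of the Hodge filtration of $\bigotimes_p\bigwedge^{r_p}\mathbb V$ is the Griffiths line bundle $\bigotimes_p\det F^p$. Let $e$ be a nonzero rational section of this bundle. Condition (D1) is clear, because the Higgs field is holomorphic on $U$.

Take $S\to W$ with $S$ smooth, such that the preimage of $W\setminus W^\circ$ is a simple normal crossing divisor with unipotent monodromies. Let $L_S$ be the divisor of $e$ as a section of the canonical extension. It is nef (see \cite{FF1}), and it satisfies (D2) by (H1) and (H2). By (H1) and Griffiths' curvature formula \cite{Gr}, it has positive degree on every curve mapping onto $C$. We conclude by \ref{say6.1}.
\end{proof}

\end{document}
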